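\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}
\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Laplace transformation of Stokes data]{Laplace transformation of Stokes data:\\ pure Gaussian type and beyond}
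\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed formula is proved for the Stokes filtrations of the Laplace transform of any differential system on the affine line whose slopes at infinity are $>1$. It covers all systems of pure Gaussian type. The Laplace transformation is also shown to preserve the quasi-Hamiltonian and symplectic structures on spaces of Stokes data, for arbitrary singularities.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
A differential system on the affine line has pure Gaussian type $C\subset\CC^*$ if it has no singularity at finite distance and its exponential factors at infinity are the $ct^2/2$, $c\in C$. Its Stokes data consist of four filtrations on a vector space. Sabbah \cite[Th.\,4.2]{Sab16} proved that the Laplace transformation leaves these data unchanged when all elements of $C$ have the same argument, and left open the explicit rule for other sets $C$. In this article we find the rule for every $C$ (Theorem \ref{th:gauss}).

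It is a special case of a formula (Theorem \ref{th:main}) valid whenever a system and its transform are both nonsingular at finite distance, that is, whenever all slopes at infinity are $>1$. The exponential factors may be ramified, of different degrees and of any multiplicities, with arbitrary lower order terms. The new solution space is the space of linear relations between decaying solutions of the original system. Each step of each new Stokes filtration is described by linear conditions read at the saddle points. The proof, in Section \ref{sec:top}, uses one estimate along rays and one Morse-type lemma on the circle.

Douçot and Hohl \cite{DH24} conjectured, for a class of systems with one slope, that the induced map between spaces of Stokes data respects their quasi-Hamiltonian structures. In Section \ref{sec:qH} we prove this for all systems with slopes $>1$, and we prove the invariance of the two-form for all holonomic modules (Theorem \ref{th:qH}). We deduce that the Laplace transformation induces algebraic symplectic isomorphisms between wild character varieties of irreducible connections on $\PP^1$, whatever their singularities (Theorem \ref{th:wcv}). The closed formula itself is not extended here to singularities at finite distance or to slopes $\leq1$.

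General descriptions of the transformed Stokes structure are due to Malgrange \cite{Mal91} and Mochizuki \cite{Moc10,Moc18}. They determine the answer in principle, but explicit rules for slopes $>1$ have been obtained only under further assumptions. Hohl \cite{Hoh22} extended Sabbah's theorem to some non-aligned sets $C$. Starting from \cite{Moc18}, Douçot and Hohl gave an algorithm for monomial factors $at^k$ with $k$ and $|a|$ fixed \cite{DH24}, and then closed formulas, by Gale duality, for symmetric irregular classes of multiplicity one \cite{DH26}. The symplectic property was known for the examples in \cite{DH24} and in the cases treated by Szabó \cite{Sza15}. Boalch \cite{Boa15} constructed symplectic isomorphisms directly in the simply-laced case.

Several tools are borrowed. The use of the sheaves $L_{<0}$ and $L/L_{<0}$ comes from \cite{Mal91}. Rapid decay cycles \cite{BE04} through saddle points are used in \cite{Moc10}, after Beilinson, Bloch, Deligne and Esnault, and Morse theory is used in \cite{HS14,KT23}. Lemma \ref{lem:double} is in the spirit of the noncommutative moment maps of \cite{CEG07,VdB08}.

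\section{Differential systems of superlinear type}
\subsection{Setting and notation}
Let $M$ be a holonomic $\CC[t]\langle\partial_t\rangle$-module. Its Laplace transform $\wh M$ is the same vector space with the action $\tau=\partial_t$, $\partial_\tau=-t$. Objects attached to $\wh M$ carry a hat. Directions at infinity are $\theta=\arg t$ and $\wh\theta=\arg\tau$.

An \emph{exponential factor} at $\theta$ is a finite linear combination $q$ of positive rational powers of $t$, determined near $\theta$. We write $q<_\theta q'$ if $e^{q-q'}$ has rapid decay in a sector around $\theta$, and $q\leq_\theta q'$ if $q<_\theta q'$ or $q=q'$. For $x=(\theta,q)$, let $\cN_x$ be the module of finite sums of terms $e^qt^\alpha(\log t)^jg$, with $\alpha\in\CC$ and $g\in\CC[[1/t]]$. Let $G_x=\Hom(M,\cN_x)$ be the space of formal solutions. The points $x$ with $G_x\neq0$ form a finite covering $\Lambda$ of $S^1$, on which $G$ is a local system.

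\begin{definition}
A system of \emph{superlinear type} is a free $\CC[t]$-module $M$ of finite rank $r$ with connection, such that each factor $q=at^k+\cdots$ occurring in $\Lambda$ has degree $k>1$.
\end{definition}

Until Section \ref{sec:qH}, $M$ is of superlinear type. We set $\varphi(x)=\arg(ae^{ik\theta})$. The open sets $\Lambda^-=\{q<_\theta0\}$ and $\Lambda^+=\{q>_\theta0\}$ of $\Lambda$ are given by $\cos\varphi<0$ and $\cos\varphi>0$.

\subsection{Stokes data}
Let $\cO$ be the ring of entire functions and $L=\Hom(M,\cO)$ the space of solutions. A growth condition on a linear map $f:M\to\cO$ always means the same condition on every $f(m)$. For $x=(\theta,q)$, let $L_{\leq x}$ consist of those $u\in L$ for which $e^{-q}u$ has moderate growth in a sector around $\theta$. These subspaces form the Stokes filtrations. They are determined by their values at all but finitely many directions.

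We use the Hukuhara--Turrittin theorem in the following form (cf.\ \cite{Mal91}, \cite[Chap.\,5]{Sab13}).
\begin{itemize}
\item At each $\theta$ there is a \emph{splitting} $L=\bigoplus V_x$, indexed by the points $x\in\Lambda$ above $\theta$, such that asymptotic expansion in a sector around $\theta$ identifies $V_x$ with $G_x$. It remains a splitting at nearby directions, and $L_{\leq(\theta,q)}=\bigoplus_{q'\leq_\theta q}V_{(\theta,q')}$ for any $q$.
\item The inhomogeneous system with polynomial right-hand side has a solution of moderate growth in a sector around $\theta$.
\end{itemize}
We denote by $\gr_x:L_{\leq x}\to G_x$ the asymptotic expansion. Its kernel is the sum of the $V_{(\theta,q')}$ with $q'<_\theta q$. The solutions of moderate growth near $\theta$ form the space $L_{<0,\theta}=\bigoplus_{q<_\theta0}V_{(\theta,q)}$, and they decay faster than any exponential. The dual system has solution space $L^*$, factors $-q$, and the dual splittings.

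\begin{remark}\label{rem:conv}
In \cite{Sab16} horizontal sections are used instead of solutions. To pass to that convention, replace the kernel $e^{-t\tau}$ below by $e^{t\tau}$, which adds $\pi$ to $\wh\theta$. Both angles also have the opposite sign there.
\end{remark}

\subsection{Formal behaviour by Laplace transformation}
For $x=(\theta,q)\in\Lambda$, let $t_\tau$ be the solution of $q'(t)=\tau$ in a sector around $\theta$. It is defined in a sector around a direction $\wh\theta$. The \emph{Legendre transform} of $x$ is $\wh x=(\wh\theta,\wh q)$, where $\wh q$ is the part of positive degree of the Puiseux series $q(t_\tau)-\tau t_\tau$. Since $\tau t_\tau\sim kat_\tau^k$, we have
\begin{equation}\label{eq:leg}
\theta+\wh\theta\equiv\varphi(x)\bmod2\pi,\qquad\wh q(\tau)\sim(1-k)at_\tau^k.
\end{equation}
Laplace's method, applied formally to $\int e^{q-t\tau}g\,dt$ at $t_\tau$, gives
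\begin{equation}\label{eq:s}
\fs_x(e^qg)=e^{q(t)-t\tau}\Bigl(\frac{-2\pi}{q''(t)}\Bigr)^{1/2}\Bigl(g+\sum_{j\geq1}D_jg\Bigr)(t)\Big|_{t=t_\tau}.
\end{equation}
Here $D_j$ is a differential operator with coefficients rational in the derivatives of $q$, which lowers the order of growth by at least $jk$. Thus $\fs_x:\cN_x\to\cN_{\wh x}$ is bijective, and it transforms $\partial_t,t$ into $\tau,-\partial_\tau$. When $x$ goes round a circle of $\Lambda$, only the sign of the square root can change. The stationary phase formula \cite{Mal91,Sab08} then reads as follows.

\begin{proposition}\label{prop:formal}
The module $\wh M$ is of superlinear type. The map $x\mapsto\wh x$ is a homeomorphism $\Lambda\to\wh\Lambda$ which sends $\Lambda^\pm$ onto $\wh\Lambda^\mp$, and its inverse is the Legendre transformation for the kernel $e^{t\tau}$. The maps $\fs_x$ induce isomorphisms $G_x\simeq\wh G_{\wh x}$, functorial in $M$ and compatible with monodromy up to a sign depending only on the circle.\qed
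\end{proposition}

\section{Topological Laplace transformation}\label{sec:top}
\subsection{Relations between decaying solutions}
Let $N$ be the vector space generated by symbols $[\theta,u]$, with $\theta\in S^1$ and $u\in L_{<0,\theta}$, subject to being linear in $u$ and locally constant in $\theta$. We set
\[
\sigma:N\longrightarrow L,\quad[\theta,u]\longmapsto u,\qquad K=\ker\sigma.
\]
Let $P$ be the space of global sections on $S^1$ of the sheaf $L/L_{<0}$. An element $p\in P$ is represented by vectors $u_j\in L$ on the intervals $[\vartheta_j,\vartheta_{j+1}]$ of a subdivision of $S^1$, with $u_j-u_{j-1}\in L_{<0,\vartheta_j}$. We define
\[
\delta:P\longrightarrow K,\qquad\delta p=\sum_j[\vartheta_j,u_j-u_{j-1}].
\]
By the relations in $N$, this does not depend on the representative.

\begin{lemma}\label{lem:dim}
The map $\sigma$ is onto, and $\dim K=\dim\wh L$.
\end{lemma}

\begin{proof}
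A solution lying in $L_{<0,\theta}$ for almost all $\theta$ lies in it for all $\theta$, because $\cos\varphi$ changes sign at each of its zeros. It is then zero by Liouville's theorem. A linear form vanishing on the image of $\sigma$ is such a solution of the dual system, so $\sigma$ is onto.

Cut $S^1$ at the directions where some factor changes sign. Then $N$ is the cokernel of the difference map from the sum of the spaces $L_{<0}$ over the cutting points to their sum over the open intervals. This map is injective by the first paragraph. Each arc of $\Lambda^-$ covers one more interval than cutting points. Hence $\dim N$ is the number of arcs of $\Lambda^-$, each counted with the rank of $G$. A circle of $\Lambda$ with $e$ sheets and degree $k$ contains $ek$ such arcs, and its Legendre transform has $e(k-1)$ sheets by \eqref{eq:leg}. Therefore $\dim N=\dim L+\dim\wh L$.
\end{proof}

We define a linear map $F$ from $N$ to $\Hom_\CC(M,\cO)$ by
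\[
F[\theta,u](m)(\tau)=\int_0^{\infty e^{i\theta}}e^{-t\tau}u(m)(t)\,dt.
\]
For $z\in N$ we have $Fz(tm)=-\partial_\tau Fz(m)$ and $Fz(\partial_tm)=\tau Fz(m)-\sigma(z)(m)(0)$. In particular $F$ sends $K$ into $\wh L$.

\subsection{The transformation rule}\label{subsec:rule}
Fix a direction $\wh\theta$ which is \emph{generic}, meaning that the factors of $\wh M$ and $0$ are totally ordered at $\wh\theta$:
\[
\wh q_1<\dots<\wh q_s<0<\wh q_{s+1}<\dots<\wh q_n.
\]
Let $\wh L_j=\wh L_{\leq(\wh\theta,\wh q_j)}$ and $\wh L_0=0$. Let $x_i=(\theta_i,q_i)\in\Lambda$ be the point with Legendre transform $(\wh\theta,\wh q_i)$. We call the $x_i$ the \emph{saddles}. By \eqref{eq:leg} they are the solutions of $\varphi(x)\equiv\theta+\wh\theta$. They lie in $\Lambda^+$ for $i\leq s$ and in $\Lambda^-$ for $i>s$.

Choose any splitting at each of the directions $\theta_i$, the same one for equal directions. Let $V_i$ be its summand indexed by $x_i$, let $r_i=\dim V_i$, and let $\pr_i:L\to V_i$ be the projection. For $i\leq s$, the map $\pr_i$ vanishes on $L_{<0,\theta_i}$. Finally, let $\Pi=\{\theta\mid\cos(\theta+\wh\theta)>0\}$ be the half-circle where $e^{-t\tau}$ decays, and let $N_\Pi\subset N$ be spanned by the symbols with $\theta\in\Pi$. We set
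\begin{align*}
N_j&=N_\Pi+\sum_{s<i\leq j}[\theta_i,V_i]&&(s\leq j\leq n),\\
P_j&=\{p\in P\mid p=0\text{ on }\Pi+\pi,\ \pr_i(p_{\theta_i})=0\text{ for }j<i\leq s\}&&(0\leq j\leq s).
\end{align*}

\begin{theorem}\label{th:main}
For any system $M$ of superlinear type, $F:K\to\wh L$ is an isomorphism. Under this isomorphism, the Stokes filtration of $\wh M$ at any generic direction $\wh\theta$ is
\[
\wh L_j=\begin{cases}\delta(P_j)&\text{if }j\leq s,\\ K\cap N_j&\text{if }j\geq s.\end{cases}
\]
Moreover, $\delta$ is injective on $P_s$, and $\bigoplus_{i>s}V_i\to N/N_\Pi$ is bijective.
\end{theorem}

The right-hand sides involve only linear algebra on the Stokes data of $M$, over any field of definition of these data. The proof occupies the rest of this section.

\subsection{Integrals along rays}
\begin{lemma}\label{lem:ray}
Let $u\in L_{<0,\theta}$ and $f=F[\theta,u]$.
\begin{enumerate}
\item The map $f$ is bounded on the half-plane $\re(\tau e^{i\theta})\geq0$.
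\item If $x=(\theta,q)\in\Lambda^-$ and $u\in L_{\leq x}$, then $f$ has the asymptotic expansion $\fs_x\circ\gr_xu$ in a sector around the direction of $\wh x$, for a choice of root in \eqref{eq:s} depending only on $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first point is clear. For the second, take $\tau$ large in a narrow sector and turn the ray of integration so that it passes through $t_\tau$. Write $t=\lambda t_\tau$ and $\psi(t)=q(t)-t\tau$. There are $R,\varepsilon>0$ such that $\re(t^2q''(t))\leq-\varepsilon k(k-1)|t|^k$ for $|t|\geq R$ and $\arg t$ near $\theta$. Integrating twice from $\lambda=1$, where $\psi'$ vanishes, gives
\[
\re\bigl(\psi(\lambda t_\tau)-\psi(t_\tau)\bigr)\leq-\varepsilon|t_\tau|^k(\lambda^k-k\lambda+k-1)\qquad(\lambda|t_\tau|\geq R).
\]
The last factor is strictly convex, with a double zero at $\lambda=1$. The amplitude $e^{-q}u(m)$ has moderate growth and an asymptotic expansion in the sector. Laplace's method therefore applies, uniformly in $\arg\tau$, to the part $|t|\geq R$ of the integral. The remaining part is $O(e^{R|\tau|})$. It is negligible, since $\wh x\in\wh\Lambda^+$ and $\deg\wh q>1$.
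\end{proof}

The lemma holds equally for $\wh M$ and the kernel $e^{t\tau}$. For any $\wh\theta$ and $\wh u\in\wh L_{<0,\wh\theta}$, set
\begin{equation}\label{eq:inv}
f(m)(t)=-\frac1{2\pi i}\int_0^{\infty e^{i\wh\theta}}e^{t\tau}\wh u(m)(\tau)\,d\tau.
\end{equation}
This map commutes with $t$ and $\partial_t$ up to constants. On a basis of $M$, it thus solves the inhomogeneous system with a polynomial right-hand side. Hence near each $\theta$ there is $u\in L$, unique modulo $L_{<0,\theta}$, such that $f-u$ has moderate growth. These classes define a section $p(\wh u)\in P$.

\begin{lemma}\label{lem:inv}
We have $F\delta p(\wh u)=\wh u$. Consequently $F:K\to\wh L$ is bijective.
\end{lemma}

\begin{proof}
Represent $p(\wh u)$ by $u_j$ on $[\vartheta_j,\vartheta_{j+1}]$ and fix $m\in M$. Let $g$ be the function equal to $(f-u_j)(m)$ on the $j$th sector. Set $w_j=(u_j-u_{j-1})(m)$ and
\[
g_1(t)=\frac1{2\pi i}\sum_j\int_0^{\infty e^{i\vartheta_j}}\frac{w_j(y)}{y-t}\,dy.
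\]
Across the $j$th ray, $g$ jumps by $-w_j$ and $g_1$ by $w_j$. The singularity of $g+g_1$ at $0$ is at most logarithmic, so $g+g_1$ is entire. At infinity $g$ has moderate growth, and $g_1$ is bounded, as one sees by moving the rays slightly. Thus $g+g_1$ is a polynomial.

Let $t\to\infty$ inside one of the sectors, in a direction where $\re(te^{i\wh\theta})<0$. There $f$ is bounded, so $u_j$ has rapid decay, and
\[
g(t)=\frac{\wh u(m)(0)}{2\pi it}+O(t^{-2}),\qquad g_1(t)=-\frac{(F\delta p(\wh u))(m)(0)}{2\pi it}+O(t^{-2}).
\]
The polynomial is therefore zero, and the two numerators agree for all $m$. Since $\wh M$ is nonsingular at $0$, the two solutions agree.

By Lemma \ref{lem:dim} for $\wh M$, the spaces $\wh L_{<0,\wh\theta}$ span $\wh L$. So $F:K\to\wh L$ is onto, and it is bijective by the same lemma for $M$.
\end{proof}

\subsection{Moving symbols to the saddles}
We return to the generic direction $\wh\theta$ of \S\ref{subsec:rule}.

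\begin{lemma}\label{lem:morse}
We have $N=N_n$.
\end{lemma}

\begin{proof}
For $x=(\theta,at^k+\cdots)\in\Lambda^-$, define the height
\[
h(x)=\frac{\max\bigl(0,-\cos(\theta+\wh\theta)\bigr)^k}{-|a|\cos\varphi(x)}.
\]
It has two properties.

(a) Where $h>0$, we have $d\log h/d\theta=k\bigl(\tan\varphi-\tan(\theta+\wh\theta)\bigr)$. Both cosines are negative there, so the critical points of $h$ are exactly the saddles.

(b) Let $x=(\theta,q)\in\Lambda^-$ and $x'=(\theta,q')$ with $q'\leq_\theta q$. Then $\deg q'\geq\deg q$. If the degrees are equal then $h(x')\leq h(x)$, and the inequality is strict if $h(x)>0$ and the leading terms differ.

Cover $S^1$ by finitely many closed intervals, each carrying a splitting. A \emph{piece} is a connected component $\Gamma$ of the part of $\Lambda^-$ above one of these intervals. It determines a summand $V_\Gamma$ of the splitting, and a subspace $N_\Gamma=[\theta,V_\Gamma]$ of $N$ which is independent of $(\theta,q)\in\Gamma$. There are finitely many pieces, and the $N_\Gamma$ span $N$.

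The function $h$ attains a minimum $h_\Gamma$ on each piece. This is clear if it vanishes somewhere on $\Gamma$. Otherwise, consider an end of $\Gamma$ not belonging to $\Gamma$, so that $\cos\varphi=0$ there. Suppose that $\cos(\theta+\wh\theta)$ also vanishes there. Both angles increase with $\theta$ and both cosines are negative on $\Gamma$, so $\varphi\equiv\theta+\wh\theta\bmod2\pi$ at this end. It would be a saddle outside $\Lambda^+\cup\Lambda^-$, contrary to genericity. Hence $h\to\infty$ at each such end, and the minimum exists.

Assume that some $N_\Gamma$ is not contained in $N_n$. Among such pieces choose $\Gamma$ with maximal degree $k$, and then with minimal $h_\Gamma$. Symbols at the ends of $\Pi$ belong to $N_\Pi$ by local constancy, so $h_\Gamma>0$. By (b) and the choice of $\Gamma$, for $y=(\theta',q')\in\Lambda^-$ we have
\begin{equation}\label{eq:ind}
[\theta',L_{\leq y}]\subset N_n\quad\text{if }\deg q'>k,\text{ or if }\deg q'=k\text{ and }h(y)<h_\Gamma.
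\end{equation}
Let $x=(\theta,q)\in\Gamma$ satisfy $h(x)=h_\Gamma$.

If $x$ is not a saddle, (a) gives a point $y\in\Lambda^-$ close to $x$, outside $\Gamma$, with $h(y)<h_\Gamma$. The splitting is still valid at $y$, so $V_\Gamma\subset L_{\leq y}$. Local constancy and \eqref{eq:ind} give $N_\Gamma\subset N_n$.

If $x$ is a saddle, use the splitting chosen at $\theta$ in \S\ref{subsec:rule} to write $V_\Gamma\subset\bigoplus_{q'\leq_\theta q}V_{(\theta,q')}$. When $q'$ has the same leading term as $q$, the point $(\theta,q')$ is again a saddle in $\Lambda^-$, and its symbols lie in $N_n$ by definition. The other summands are covered by (b) and \eqref{eq:ind}. Again $N_\Gamma\subset N_n$, which is a contradiction.
\end{proof}

\begin{corollary}\label{cor:dual}
The map $P_s\to\bigoplus_{i\leq s}V_i$, $p\mapsto(\pr_i(p_{\theta_i}))_i$, is injective.
\end{corollary}

\begin{proof}
A section $p\in P$ defines a linear form $[\theta,v]\mapsto v(p_\theta)$ on the space $N$ of the dual system. If this form is zero, then $p_\theta=0$ for almost all $\theta$, hence $p=0$. Apply Lemma \ref{lem:morse} to the dual system and the direction $\wh\theta+\pi$. The half-circle is now $\Pi+\pi$, and the negative saddles are the $(\theta_i,-q_i)$ with $i\leq s$. The corresponding summands of the dual splittings consist of the linear forms factoring through $\pr_i$. Hence an element of the kernel defines the zero form.
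\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The first assertion is Lemma \ref{lem:inv}. By Proposition \ref{prop:formal}, $\dim\wh L_j=r_1+\dots+r_j$.

Let $j\geq s$. By Lemma \ref{lem:ray}, in a sector around $\wh\theta$ the elements of $F(N_\Pi)$ are bounded, and those of $F[\theta_i,V_i]$ ($i>s$) are $e^{\wh q_i}$ times a function of moderate growth. Thus $F(K\cap N_j)\subset\wh L_j$. By Lemma \ref{lem:morse}, the codimension of $K\cap N_j$ in $K$ is at most $\sum_{i>j}r_i$, which is the codimension of $\wh L_j$ in $\wh L$. So the inclusion is an equality. The case $j=s$ also gives $\dim N/N_\Pi=\sum_{i>s}r_i$, hence the last assertion.

Let $j\leq s$ and $\wh u\in\wh L_j$. We apply Lemma \ref{lem:ray} to the integral \eqref{eq:inv}. Its first point shows that $p(\wh u)$ vanishes on $\Pi+\pi$. For $j<i\leq s$ we have $\wh u\in\wh L_{\leq\wh x_i}$ and $\gr_{\wh x_i}\wh u=0$, so by its second point $e^{-q_i}f$ has rapid decay near $\theta_i$. Since $q_i>_{\theta_i}0$, the same holds for $e^{-q_i}u$ whenever $u$ represents $p(\wh u)$ at $\theta_i$. Hence $\pr_i(u)=0$. We have shown that $p(\wh u)\in P_j$, and Lemma \ref{lem:inv} gives $\wh L_j\subset F\delta(P_j)$. By Corollary \ref{cor:dual}, $\dim P_j\leq r_1+\dots+r_j$. Therefore $F\delta$ maps $P_j$ bijectively onto $\wh L_j$.
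\end{proof}

\section{Computation for systems of pure Gaussian type}\label{sec:gauss}
Let $M$ be of pure Gaussian type $C$, where $C\subset\CC^*$ is any finite set. Then $\wh M$ has the same rank $r$ and the factors $\wh c\,\tau^2/2$, with $\wh c=-1/c$. After rotating $t$ and $\tau$ by opposite angles, we may assume that the numbers $\re c$ are distinct and nonzero, and likewise the numbers $\re\wh c$. All but finitely many angles will do.

For $\nu\in\ZZ/4\ZZ$, the order at the direction $\nu\pi/2$ is given by $c<_\nu c'$ if $(-1)^\nu\re(c-c')<0$. The Stokes data of $M$ are the four filtrations $L_{\leq_\nu\bullet}$ at these directions. Consecutive filtrations are opposite, and the grading
\[
L=\bigoplus_{c\in C}G^{(\nu)}_c,\qquad G^{(\nu)}_c=L_{\leq_\nu c}\cap L_{\leq_{\nu+1}c},
\]
is a splitting at every point of $I^{(\nu)}=[\nu\pi/2,(\nu+1)\pi/2]$ (cf.\ \cite[\S2]{Sab16}). Let $\pi^{(\nu)}_c$ be its projections. We set
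\[
A^\nu=L_{<0,\nu\pi/2},\qquad
(V^\nu_c,\pr^\nu_c)=\begin{cases}(G^{(\nu-1)}_c,\pi^{(\nu-1)}_c)&\text{if }\im(c^2)>0,\\
(G^{(\nu)}_c,\pi^{(\nu)}_c)&\text{if }\im(c^2)\leq0.\end{cases}
\]

\begin{theorem}\label{th:gauss}
The Stokes data of $\wh M$ consist of the space
\[
\wh L=\{a\in A^0\oplus A^1\oplus A^2\oplus A^3\mid a_0+a_1+a_2+a_3=0\}
\]
with the following filtrations, where $b$ runs through $C$. If $\wh c>_\nu0$, then
\[
\wh L_{\leq_\nu\wh c}=\Bigl\{a\in\wh L\Bigm|a_{2-\nu}\in\sum_{0<_\nu\wh b\leq_\nu\wh c}V_b^{2-\nu}\Bigr\}.
\]
If $\wh c<_\nu0$, then
\[
\wh L_{\leq_\nu\wh c}=\bigl\{a\in\wh L\bigm|a_{2-\nu}=0,\ \pr_b^{-\nu}(a_{1-\nu})=0\text{ whenever }\wh c<_\nu\wh b<_\nu0\bigr\}.
\]
\end{theorem}

\begin{proof}
On $I^{(\mu)}$, each factor is negative on a subinterval containing one of the two ends. So every symbol at a point of $I^{(\mu)}$ is a sum of symbols at the ends, and the map $\bigoplus A^\mu\to N$, $a\mapsto\sum[\mu\pi/2,a_\mu]$, is onto. Both spaces have dimension $2r$, by $L=A^\mu\oplus A^{\mu+1}$ and Lemma \ref{lem:dim}. This identifies $K$ with the space in the statement.

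Take $\wh\theta=\nu\pi/2$ and $\mu=-\nu$. Then $\Pi$ is the interior of $I^{(\mu-1)}\cup I^{(\mu)}$, so $N_\Pi=\{a_{\mu+2}=0\}$. There is one saddle for each $b\in C$, in the direction $\theta_b=\nu\pi/2-\arg b$. Let $\alpha_b\in(-\pi/2,\pi/2)$ be congruent to $\arg b$ modulo $\pi$. It has the sign of $\im(b^2)$, and
\[
\theta_b=\begin{cases}(\mu+2)\pi/2-\alpha_b&\text{if }\wh b>_\nu0,\\ \mu\pi/2-\alpha_b&\text{if }\wh b<_\nu0.\end{cases}
\]
We can therefore use the summand $V_b^{\mu+2}$ in the first case and the projection $\pr_b^\mu$ in the second.

In the first case $\varphi$ runs from $\pi-\alpha_b$ to $\pi+\alpha_b$ as $\theta$ runs from $\theta_b$ to $(\mu+2)\pi/2$. The factor stays negative, so $[\theta_b,u]=[(\mu+2)\pi/2,u]$ for $u\in V_b^{\mu+2}$. The first formula follows from Theorem \ref{th:main}.

By the same theorem, $\delta:P_s\to K\cap N_\Pi$ is bijective. The inverse image of $a$ is the section $p$ represented by $a_{\mu-1}$ on $I^{(\mu-1)}$, by $-a_{\mu+1}$ on $I^{(\mu)}$, and by $0$ elsewhere. If $\wh b<_\nu0$, then $\pr_b^\mu$ vanishes on $A^\mu$, which contains $a_{\mu-1}+a_{\mu+1}$. Thus $\pr^\mu_b(p_{\theta_b})=-\pr^\mu_b(a_{\mu+1})$ for either sign of $\alpha_b$. This gives the second formula.
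\end{proof}

\begin{corollary}\label{cor:half}
Assume that $\re c>0$ for all $c\in C$. Then $a\mapsto a_1$ identifies $\wh L$ with $L$, and
\[
\wh L_{\leq_\nu\wh c}=\sum_{\wh b\leq_\nu\wh c}V^\nu_b\quad(\nu\text{ odd}),\qquad
\wh L_{\leq_\nu\wh c}=\bigcap_{\wh b>_\nu\wh c}\ker\pr^\nu_b\quad(\nu\text{ even}).
\]
If moreover $\re c$ and $\re\wh c$ order $C$ in the same way, then $\wh L_{\leq_\nu\wh c}=L_{\leq_\nu c}$ for all $\nu$ and $c$.
\end{corollary}

\begin{proof}
Here $A^0=A^2=0$ and $A^1=A^3=L$. For the last assertion, the $V^\nu_b$ split the filtration $L_{\leq_\nu\bullet}$, and the $\pr_b^\nu$ split the dual filtration.
\end{proof}

\begin{remark}
If all elements of $C$ have the same argument, a rotation makes them real and positive. Corollary \ref{cor:half} and Remark \ref{rem:conv} then give \cite[Th.\,4.2]{Sab16}. In general the filtrations change. For instance, if $C$ lies in the open first quadrant, then $\wh L_{\leq_\nu\wh c}=\bigoplus_{\wh b\leq_\nu\wh c}G_b^{(\nu-1)}$ for every $\nu$.
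\end{remark}

\section{Behaviour of the quasi-Hamiltonian structure}\label{sec:qH}
\subsection{Formal data of holonomic modules}
Now $M$ is any holonomic module. At a point $a\in\CC$ we define circles of exponential factors and modules $\cN_x$ as at infinity, using the coordinate $t-a$. There is one change: for $q=0$ we divide $\cN_x$ by $\CC[[t-a]]$. Then $G_x=\Hom(M,\cN_x)$ is the space $\Phi_a$ of formal microsolutions. Without this division one gets the space $\Psi_a$ of regular formal solutions. All circles are oriented like the boundary of the real blow-up of $\PP^1$, that is, counterclockwise at infinity and clockwise at finite points.

We recall the stationary phase formula \cite{Mal91,Sab08} in the functorial form that we need.

\begin{proposition}\label{prop:general}
The Legendre transformation is an orientation-preserving homeomorphism from the union of all circles for $t$ to the union of all circles for $\tau$. There are isomorphisms $G_x(M)\simeq G_{\wh x}(\wh M)$, functorial in $M$ and compatible with monodromy up to a sign depending only on the circle.
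\end{proposition}

\begin{proof}
It suffices to have isomorphisms $\cN_x\simeq\cN_{\wh x}$ transforming $\partial_t,t$ into $\tau,-\partial_\tau$, with this behaviour under monodromy. If $q''\neq0$, they are still given by \eqref{eq:s}, an expansion whose small parameter is $1/(t^2q'')$ or $1/((t-a)^2q'')$.

If $q=0$ at $a\in\CC$, integrate term by term along a Hankel contour. This sends $(t-a)^\alpha$ to $e^{-a\tau}\tau^{-\alpha-1}/\Gamma(-\alpha)$, up to a nowhere vanishing entire function of $\alpha$. Logarithms are treated by differentiating in $\alpha$. The resulting map is onto with kernel $\CC[[t-a]]$, and it turns clockwise monodromy into counterclockwise monodromy. The case $q=bt$ at infinity follows by exchanging $t$ and $\tau$.

Finally, the derivative of $\arg\tau$ is $k-1>0$ for a factor of degree $k>1$ at infinity, and $-k-1<0$ for a factor of degree $k$ at a finite point. The remaining case is inverse to the latter. So orientations are preserved.
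\end{proof}

\subsection{Spaces of framed Stokes data}
Choose a point $x_i$ on each circle. A \emph{type} is a finitely supported family $d=(d_i)$ of integers $\geq0$. A \emph{framed module} of type $d$ is a holonomic module together with isomorphisms $G_{x_i}\simeq\CC^{d_i}$. Its formal monodromies are elements $T_i\in\GL_{d_i}$, and $H_d=\prod\GL_{d_i}$ acts by changing the frames.

Framed modules of type $d$ are classified by a quasi-Hamiltonian $H_d$-space $R_d$, possibly empty, whose construction we recall. Let $S\subset\CC$ be the set of points carrying a circle with $d_i\neq0$. By \cite[Chap.\,IV]{Mal91}, a module with singularities in $S$ amounts to the Stokes data of a connection on $\CC\smallsetminus S$, together with maps $u_a:\Psi_a\to\Phi_a$ and $v_a:\Phi_a\to\Psi_a$ for $a\in S$, such that $1+v_au_a$ is the monodromy on $\Psi_a$. The monodromy on $\Phi_a$ is then $1+u_av_a$.

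Framed Stokes data of connections form a smooth affine twisted quasi-Hamiltonian space (\cite{Boa14}, \cite[Th.\,1]{BY15}). We use the trace form, and we take the slice where all frames on one circle are obtained by transport from $x_i$. The pairs $(u_a,v_a)$ with $1+v_au_a$ invertible form the quasi-Hamiltonian space of \cite{VdB08}. We glue these spaces along $\prod\GL(\Psi_a)$, which acts freely because of the frames at infinity. The result is $R_d$. For superlinear type there is no gluing, and $R_d$ is the reduced representation variety of \cite{DH24}. We only use the following properties.

\begin{enumerate}
\item[(R1)] The variety $R_d$ is smooth. For a finite-dimensional local $\CC$-algebra $A$, the set $R_d(A)$ classifies holonomic modules with an action of $A$ and $A$-linear frames $G_{x_i}\simeq A^{d_i}$.
\item[(R2)] With a sign convention fixed once and for all, the contraction of the two-form $\omega_d$ with the vector field of $\xi\in\operatorname{Lie}H_d$ is
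\[
\iota_\xi\omega_d=\tfrac12\sum_i\tr\bigl(\xi_i(T_i^{-1}dT_i+dT_i\,T_i^{-1})\bigr).
\]
\item[(R3)] The direct sum map $R_d\times R_d\to R_{2d}$ pulls $\omega_{2d}$ back to the sum of the forms $\omega_d$ on the two factors.
\end{enumerate}
Property (R1) holds because the classification is a $\CC$-linear anti-equivalence of categories. The spaces involved are free over $A$: a fibre of the local system is a direct sum of the $G_x$ at infinity, and $\Psi_a$ is a direct summand of a fibre. Property (R2) is the moment map axiom, restricted to the slice. Property (R3) holds because $\omega_d$ is a sum of traces of words in the defining matrices, their inverses and their differentials, with the same words for $d$ and $2d$.

We also use that Stokes matrices depend algebraically on Stokes filtrations: a framed algebraic family of Stokes-filtered local systems defines a morphism to the variety of Stokes matrices (\cite{BV89,LR94}, cf.\ \cite{Boa21}).

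\subsection{The two-form is determined by the formal monodromy}
\begin{lemma}\label{lem:double}
Let $d$ and $d'$ be two types. Suppose given, for $m=1,2$, maps $f_m:R_{md}(A)\to R_{md'}(A)$, natural in $A$ as in \textup{(R1)}, and a bijection between the supports of $d$ and $d'$ which identifies $H_d$ with $H_{d'}$. Assume that
\begin{enumerate}
\item $f_2$ is $H_{2d}(A)$-equivariant,
\item $T_i\circ f_2=\varepsilon_iT_i$ for some constants $\varepsilon_i\neq0$,
\item $f_2(\rho\oplus\rho')=f_1(\rho)\oplus f_1(\rho')$.
\end{enumerate}
Then the tangent map of $f_1$ at every point pulls $\omega_{d'}$ back to $\omega_d$.
\end{lemma}

\begin{proof}
The maps $f_m$ define morphisms on the formal neighbourhood of every point. On these neighbourhoods, set $\eta_m=f_m^*\omega_{md'}-\omega_{md}$. By (1), (2) and (R2), we have $\iota_\xi\eta_2=0$ for all $\xi\in\operatorname{Lie}H_{2d}$.

Fix $\rho\in R_d$, and let $W$ be the tangent space of $R_{2d}$ at $\rho\oplus\rho=\rho\otimes\CC^2$. The subgroup $\GL_2\subset H_{2d}$ acting on $\CC^2$ fixes this point. So the vector field of any $\xi\in\mathfrak{gl}_2$ vanishes there, and the linear term of the identity $\iota_\xi\eta_2=0$ reads
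\[
\eta_2(\xi w,w')=0\qquad(w,w'\in W).
\]
The group $\GL_2$ is connected, so it acts trivially on $W/\mathfrak{gl}_2W$. It contains the exchange of the two summands. Hence, for tangent vectors $\alpha,\beta$ at $\rho$, the vector $(\alpha,-\alpha)=(\alpha,0)-(0,\alpha)$ lies in $\mathfrak{gl}_2W$. By (3) and (R3) we conclude that
\[
\eta_1(\alpha,\beta)=\eta_2\bigl((\alpha,-\alpha),(\beta,0)\bigr)=0.\qedhere
\]
\end{proof}

Proposition \ref{prop:general} transports types and frames from $M$ to $\wh M$. By (R1), the Laplace transformation thus gives bijections $\mathcal F_d:R_d(A)\to R_{\wh d}(A)$, natural in $A$. In particular it gives a bijection on points and isomorphisms between their formal neighbourhoods.

\begin{theorem}\label{th:qH}
\mbox{}
\begin{enumerate}
\item For every type $d$, we have $\mathcal F_d^*\omega_{\wh d}=\omega_d$ at every point of $R_d$.
\item For superlinear type, $\mathcal F_d$ is an algebraic isomorphism of quasi-Hamiltonian spaces, the moment maps being matched by $\wh T_i=\pm T_i$.
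\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{prop:general}, the maps $\mathcal F_d$ and $\mathcal F_{2d}$ satisfy the assumptions of Lemma \ref{lem:double}. This proves (1).

For (2) it remains to prove algebraicity. The universal Stokes matrices give splittings which depend algebraically on the point of $R_d$. The spaces $N$, $K$, $N_j$, $P_j$, $K\cap N_j$ and $\delta(P_j)$ are successive kernels, cokernels and images of maps of vector bundles. Their dimensions are constant by Lemma \ref{lem:dim} and Theorem \ref{th:main}. Since $R_d$ is reduced, they are vector bundles whose formation commutes with base change.

Transport along a circle is algebraic, so we may assume that each base point is a saddle $x_j\in\Lambda^-$ for some generic direction. By Lemma \ref{lem:ray}, the identification $\wh G_{\wh x_j}\simeq G_{x_j}$ is then, up to a fixed sign,
\[
(K\cap N_j)/(K\cap N_{j-1})\simeq N_j/N_{j-1}\simeq V_j,
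\]
which is algebraic. We obtain a morphism $R_d\to R_{\wh d}$. It agrees with $\mathcal F_d$ on $A$-points, by Theorem \ref{th:main} applied to the underlying systems over $\CC$, with $A$-linear splittings. It is therefore bijective and étale, hence an isomorphism.
\end{proof}

\begin{remark}
Theorem \ref{th:qH}(2) contains the conjecture of \cite{DH24}. The normalization of the frames chosen there does not matter, since Lemma \ref{lem:double} applies to any rule with the three stated properties.
\end{remark}

\subsection{Wild character varieties}
Fix a type $d$ and conjugacy classes for the $T_i$. Let $Y\subset R_d$ be the smooth subvariety of simple modules with monodromies in these classes. The quotient $B=Y/H_d$ is a smooth symplectic variety, by quasi-Hamiltonian reduction. Let $\wh B$ be the variety attached to the transformed formal data. We leave aside the case where $M$ or $\wh M$ is supported at a point, in which $B$ and $\wh B$ are points.

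A module $M$ in $Y$ is the minimal extension of an irreducible connection $E$ on $\CC\smallsetminus S$. Thus $u_a$ is onto and $v_a$ is injective. The reduction by $\GL(\Phi_a)$ of the space of such pairs is a single conjugacy class in $\GL(\Psi_a)$, on which the moment map axiom determines the two-form. Hence $B$ is the usual symplectic wild character variety of irreducible connections with prescribed formal data \cite{Boa14,BY15}.

\begin{theorem}\label{th:wcv}
The Laplace transformation induces an algebraic symplectic isomorphism $B\to\wh B$.
\end{theorem}

For algebraicity we use the method of \cite[\S3]{Sab16} and \cite[\S3]{HS14}, which rests on two results. Let $g:Z\to\Delta$ be a projective morphism from a smooth surface to a disc. Let $\cV$ be a meromorphic flat bundle on $Z$ whose polar divisor has normal crossings and contains $g^{-1}(0)$. Let $\wt g:\wt Z\to\wt\Delta$ be the map of real blow-ups. First, the moderate de Rham complex of $g_+\cV$ is, up to the usual shift, the derived direct image by $\wt g$ of that of $\cV$ \cite[Cor.\,4.7.5]{Moc14}. Second, if $\cV$ is good, the factor $0$ being included in the goodness condition, then its moderate de Rham complex reduces to the sheaf of moderate horizontal sections (cf.\ \cite[Chap.\,12]{Sab13}).

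\begin{proof}[Proof of Theorem \ref{th:wcv}]
We work with horizontal sections, which replaces Stokes data by their duals. Let $M_*\supset M$ be the direct image of $E$ on the line. The type of $\wh{M_*}$ is constant on $Y$. Let $\psi$ be one of its exponential factors at a singular point, defined on a ramified disc $\Delta$ around that point.

After point blow-ups $Z\to\PP^1\times\Delta$, the pull-back $\cV$ of $E$, twisted by the connection $d+d(\psi-t\tau)$, is good. This is a condition on the functions $q(t)-t\tau+\psi(\tau)$ only, so the same $Z$ serves for all points of $Y$. Each stalk of the sheaf of moderate horizontal sections of $\cV$ is zero, or a fibre of the local system of $E$, or a sum of steps of a Stokes filtration of $E$. Which one occurs is decided by the growth of these same functions. It is therefore constant on the cells of a subanalytic triangulation independent of the point of $Y$.

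By the two quoted results, the step of index $\psi$ of the Stokes filtration of $\wh{M_*}$ at $\wh\theta$ is the only cohomology group of this sheaf on the compact fibre $\wt g^{-1}(\wh\theta)$. The cellular cochains form a finite complex of algebraic vector bundles on $Y$, with cohomology in a single degree at each point. So this step is a vector bundle whose formation commutes with base change. The same argument applies to the moderate and rapid decay cohomologies of $E$ twisted by $d-\tau\,dt$, for $\tau$ nonsingular. The former are the fibres of the local system of $\wh{M_*}$. Parallel transports, and the inclusions of the steps in the fibres, are algebraic too: they are obtained by restricting cochains from the inverse image of a segment to the fibres over its ends.

The local system of $\wh M\subset\wh{M_*}$ is the image of rapid decay cohomology in moderate cohomology, and its Stokes filtrations are the induced ones. These images and intersections have constant rank on the reduced variety $Y$, by Proposition \ref{prop:general}. They are therefore subbundles, and their formation commutes with base change. Thus the bijection $B\to\wh B$ is a morphism.

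The module underlying a $\CC[\epsilon]/(\epsilon^2)$-point of $Y$ is an extension of $M$ by itself, hence is again a minimal extension. The above description applies to it, and shows that the differential of our morphism is induced by $\mathcal F_d$. By Theorem \ref{th:qH}(1) and the relations $\wh T_i=\pm T_i$, this differential preserves the reduced forms. The morphism is bijective and étale, hence an isomorphism.
\end{proof}

\end{document}
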